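\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}} \newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial} \newcommand{\dt}{\partial_t}
\newcommand{\cL}{\mathcal{L}} \newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}} \newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}} \newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}} \newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}} \newcommand{\sN}{\mathsf{N}}
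\newcommand{\sR}{\mathsf{R}} \newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[Absence of echo chains in the Boussinesq equations]{On the absence of
  echo chains in the inviscid Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the inviscid 2D Boussinesq equations near the Couette flow
  $v=(y,0)$ with temperature $\theta=\alpha y$, $\alpha>\frac14$. We prove that
  perturbations of size $\epsilon$ in a Sobolev space obey the linear inviscid
  damping rates up to time $\delta\epsilon^{-2}$. So far this was known for
  Gevrey data. On the same time scale, the full linearized problem around
  traveling waves of size $\epsilon$ amplifies the energy norm at frequency
  $\xi$ by at most $C(1+\min(t,|\xi|))^{1/2}$, just as for Couette flow itself.
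  In particular, the conjectured norm inflation by
  $\exp((\epsilon|\xi|)^{2/3})$ does not occur. The time scale is optimal: up
  to a larger multiple of $\epsilon^{-2}$ the linearized problem admits no
  estimate with a polynomial constant and a finite loss of derivatives.
\end{abstract}
\maketitle

\section{Introduction and Main Results}
\label{sec:intro}

This article is concerned with the inviscid Boussinesq system on
$\Omega=\T\times\R$,
\begin{align}
  \label{eq:B}
  \dt v+v\cdot\nabla v+\nabla p=\theta e_2,\qquad
  \dt\theta+v\cdot\nabla\theta=0,\qquad \di v=0,
\end{align}
and with its solutions close to the equilibrium
\begin{align}
  \label{eq:ground}
  v=(y,0),\qquad \theta=\alpha y,\qquad \alpha>\tfrac14 .
\end{align}

This equilibrium is spectrally stable by the criterion of Miles and Howard
\cite{Mi,Ho}, and its linearization is well understood \cite{Ha,YL,BCZD}. Up to
their $x$-averages, the horizontal velocity and the temperature decay like
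$t^{-1/2}$. The vertical velocity decays like $t^{-3/2}$, while the vorticity
grows like $t^{1/2}$. A perturbation of size $\epsilon$ can therefore remain
small only up to times of order $\epsilon^{-2}$. Bedrossian, Bianchini, Coti
Zelati and Dolce \cite{BBCZD} proved that the nonlinear solution has these rates
on that time scale, for data in a Gevrey class of index less than $2$. The
Gevrey assumption serves to absorb chains of echoes. Such chains do occur for
the Euler equations \cite{BM,DM,DZ}, and in \cite{BBCZD} the assumption is
considered likely to be sharp for \eqref{eq:B} as well. The nonlinear Sobolev
results near \eqref{eq:ground} that we know of rely on dissipation
\cite{ZZ,Kn}.

Zillinger \cite{Zi} examined the echoes by linearizing around explicit traveling
waves of size $\epsilon$. His main theorem concerns a simplified model, in which
the transport by the wave is omitted. For times up to a small multiple of
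$\epsilon^{-2}$ it controls the norm inflation at vertical frequency $\xi$ by
means of the weight
\begin{align}
  \label{eq:old}
  \exp\Big(C\min\big((\epsilon|\xi|^{1+\gamma})^{2/3-2\gamma},\epsilon^{-2}\big)\Big)
\end{align}
with a small $\gamma$, and by a constant if $|\xi|\ge c\epsilon^{-4}$. He
conjectures that the weight $\exp((\epsilon|\xi|)^{2/3})$ is optimal for the
nonlinear problem in the range $\epsilon^{-1}\le|\xi|\lesssim\epsilon^{-4}$.

We show that stable stratification removes the echo chains. There are three
aims:
\begin{itemize}
\item For the full linearized problem around the waves, we replace
  \eqref{eq:old} by a sharp algebraic bound.
\item For the nonlinear problem, we prove stability and inviscid damping up to
  time $\delta\epsilon^{-2}$ for Sobolev data.
\item We show that the time scale $\epsilon^{-2}$ cannot be improved in the
  linear bound, or in the nonlinear stability estimate.
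\end{itemize}

We first recall the waves. The coefficients used in \cite{Zi} are
$f=(1+t^2)z'$ and $g=-\alpha z$.

\begin{lemma}[compare {\cite[Lemma 1.2]{Zi}}]
  \label{lem:wave}
  Let $z$ be a real solution of $((1+t^2)z')'+\alpha z=0$. Then
  \begin{align*}
    v_*=(y,0)+z'(t)\sin(x-ty)\,(t,1),\qquad
    \theta_*=\alpha y-\alpha z(t)\sin(x-ty)
  \end{align*}
  solve \eqref{eq:B}. We call $|z(0)|+|z'(0)|$ the \emph{size} of this traveling
  wave. If the size is at most $\epsilon$, then
  $|z^{(j)}(t)|\le C_j\epsilon(1+t)^{-1/2-j}$ for all $j\ge0$.
\end{lemma}

The linearization of \eqref{eq:B} around a solution $(v,\theta)$ is
\begin{align}
  \label{eq:lin}
  \begin{split}
    \dt u+v\cdot\nabla u+u\cdot\nabla v+\nabla p&=\vartheta e_2,\qquad \di u=0,\\
    \dt\vartheta+v\cdot\nabla\vartheta+u\cdot\nabla\theta&=0 .
  \end{split}
\end{align}
For a traveling wave let $S(t)$ be its solution operator in the energy norm
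$(\|u\|_{L^2}^2+\alpha^{-1}\|\vartheta\|_{L^2}^2)^{1/2}$. In the coordinates
$(x-ty,y)$ the coefficients do not depend on $y$. We write $S_\xi(t)$ for the
solution operator at frequency $\xi\neq0$ in $y$.

\begin{theorem}[Sharp bound on norm inflation]
  \label{thm:lin}
  Let $\alpha>\frac14$. There are $\delta,\epsilon_0,C>0$ such that for every
  traveling wave of size at most $\epsilon\le\epsilon_0$, all $\xi\ne0$ and all
  $0\le t\le\delta\epsilon^{-2}$,
  \begin{gather}
    \label{eq:main1}
    \|S_\xi(t)\|\le C\big(1+\min(t,|\xi|)\big)^{1/2},\\
    \label{eq:main2}
    C^{-1}(1+t)^{1/2}\le\|S(t)\|\le C(1+t)^{1/2}.
  \end{gather}
\end{theorem}

\begin{theorem}[Nonlinear stability in Sobolev spaces]
  \label{thm:nl}
  There is an integer $N$ such that for every $\alpha>\frac14$ there are
  $\delta,\epsilon_0,C>0$ with the following property. Let $(v_*,\theta_*)$ be a
  traveling wave of size at most $\epsilon\le\epsilon_0$, where $z=0$ is
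  allowed. Let
  \begin{align*}
    (v,\theta)(0)=(v_*,\theta_*)(0)+(u^{in},\vartheta^{in}),\qquad
    \di u^{in}=0,\qquad \|(u^{in},\vartheta^{in})\|_{H^N}\le\epsilon .
  \end{align*}
  Then the solution of \eqref{eq:B} exists on $[0,\delta\epsilon^{-2}]$ and
  satisfies
  \begin{align}
    \label{eq:rates}
    \begin{split}
      \|v_1-y\|+\|\theta-\alpha y\|&\le C\epsilon,\\
      \|(v_1)_{\ne}\|+\|\theta_{\ne}\|+(1+t)\|v_2\|&\le C\epsilon(1+t)^{-1/2},\\
      \|\nabla(v-(y,0))\|+\|\nabla(\theta-\alpha y)\|&\le C\epsilon(1+t)^{1/2}.
    \end{split}
  \end{align}
  These bounds hold in $L^\infty$, and also in $L^2$ if $z=0$. Any two such
  solutions with the same wave satisfy
  \begin{align}
    \label{eq:lip}
    \|(v-\tilde v,\theta-\tilde\theta)(t)\|_{L^2}
    \le C(1+t)^{1/2}\|(v-\tilde v,\theta-\tilde\theta)(0)\|_{L^2}.
  \end{align}
\end{theorem}

\begin{theorem}[Optimality of the time scale]
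  \label{thm:time}
  Let $\alpha>\frac14$. There is $A>0$ such that for every $M\in\N$, all
  $\epsilon\le\epsilon_0(\alpha,M)$ and every traveling wave of size $\epsilon$,
  \begin{align*}
    \sup_{0\le t\le A\epsilon^{-2}}\|S(t)\|_{H^M\to L^2}\ge\epsilon^{-M}.
  \end{align*}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item For Couette flow itself $\sup_{s\le t}\|S_\xi(s)\|$ is comparable to the
  right-hand side of \eqref{eq:main1}. So the wave adds no growth to the Orr
  mechanism, and half a derivative in $y$ replaces the weight \eqref{eq:old}.
\item For $\epsilon^{-1}\ll|\xi|\ll\epsilon^{-4}$ the echo chain predicted in
  \cite{Zi} starts at time $(|\xi|\epsilon^{-2})^{1/3}\ll\epsilon^{-2}$. By
  \eqref{eq:main1} and \eqref{eq:lip} the corresponding norm inflation takes
  place neither in the linearized nor in the nonlinear problem. Thus the
  conjecture of \cite{Zi} fails on $[0,\delta\epsilon^{-2}]$, and the damping
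  rates of \cite{BBCZD} do not require Gevrey regularity.
\item We work with the full system \eqref{eq:lin} and make no claim about the
  simplified model. In the symmetrized unknowns $(Z,Q)$ of \cite{BBCZD,Zi} we
  also obtain a polynomial bound (Corollary \ref{cor:ZQ}), but we do not claim
  that it is sharp.
\item Theorem \ref{thm:time} establishes at the linear level the overturning
  instability anticipated in \cite{BBCZD}. Since $S(t)$ is the derivative of the
  solution map, \eqref{eq:lip} also fails if $\delta$ is replaced by $A$.
  Nonlinear instability, in the sense of a deviation comparable to the wave, is
  not proved here. Our $N$ is large, and the optimal value remains open.
\end{itemize}

The main new ingredient is an energy estimate for the half-order time integral
of the Lagrangian displacement. It is a time-dependent version of Howard's
substitution \cite{Ho}. The other tools are classical. Displacements as linear
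unknowns go back to \cite{FR}, and the view of the Lagrangian equations as an ODE
without loss of derivatives to \cite{EM}; see \cite{LWZ} for stratified fluids
and \cite{Fr} for isopycnal coordinates. We use approximate solutions of high
order as in \cite{Gr}, and short wave solutions as in \cite{FV,LH}.

The article is organized as follows:
\begin{itemize}
\item Section \ref{sec:hom} treats the linearization around \eqref{eq:ground}
  and introduces the Lagrangian unknowns.
\item Section \ref{sec:echo} explains why the echoes cancel, and proves the
  energy estimate and Theorem \ref{thm:lin}.
\item Section \ref{sec:nl} proves Theorem \ref{thm:nl}.
\item Section \ref{sec:time} proves Theorem \ref{thm:time}.
\end{itemize}

\subsection*{Notation}
Throughout, $\lambda=\lambda(t)=1+t$, $\langle\tau\rangle=(1+\tau^2)^{1/2}$, and a
dot denotes $\dt$. From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer
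to $L^2$. Constants in $\lesssim$ and $\approx$ depend only on $\alpha$ and on
any indicated subscripts. We write $q_=$ for the average of $q$ in the periodic
variable and $q_{\ne}=q-q_=$. Further, $\nabla^\perp=(-\p_2,\p_1)$,
$\curl=\nabla^\perp\cdot$ and $(\nabla U)_{ij}=\p_jU_i$. The space of divergence
free fields in $L^2$ is $\cH$, the orthogonal projection onto it is $\PP$, and
$\PP^\perp=1-\PP$. The same letters are used at a fixed frequency $\xi$. Finally,
\begin{align*}
  B_0=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
  D=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},\qquad
  \|w\|_t=\|D(t)^{-1}w\| .
\end{align*}

\section{The Homogeneous Problem, Waves and Lagrangian Unknowns}
\label{sec:hom}

\subsection{The Homogeneous Problem}
Consider the linearization around \eqref{eq:ground} in the coordinates
$(x-ty,y)$. The Fourier coefficient of the temperature at frequency $(k,\xi)$,
$k\neq0$, solves
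\begin{align}
  \label{eq:ode}
  \dt\big((1+\tau^2)\dot b\big)+\alpha b=r,\qquad \tau=t-t_*,
\end{align}
with $r=0$ and $t_*=\xi/k$. The energy of this mode is a constant multiple of
$(1+\tau^2)|\dot b|^2+\alpha|b|^2$. The next lemma is a form of the known linear
estimate \cite{Ha,YL,BCZD}.

\begin{lemma}
  \label{lem:ode}
  Let $b$ solve \eqref{eq:ode} and put
  $\mathcal M=\langle\tau\rangle^{1/2}|b|+\langle\tau\rangle^{3/2}|\dot b|$. Then
  for all $s,t$,
  \begin{align*}
    \mathcal M(t)\lesssim\mathcal M(s)
    +\Big|\int_s^t\langle\tau\rangle^{-1/2}|r|\Big| .
  \end{align*}
  There is $C=C(\alpha)$ such that, if $r=0$ and $b$ is real, then $b$ vanishes
  somewhere in $\{\tau_1\le\tau\le C\tau_1\}$ for every $\tau_1\ge C$.
\end{lemma}

\begin{proof}
  Put $\tau=\sinh\kappa$ and $\tilde b=(\cosh\kappa)^{1/2}b$. Then
  \begin{align*}
    \p_\kappa^2\tilde b+\Big(\alpha-\frac14-\frac1{4\cosh^2\kappa}\Big)\tilde b
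    =(\cosh\kappa)^{1/2}r,\qquad
    \mathcal M\approx|\tilde b|+|\p_\kappa\tilde b| .
  \end{align*}
  Since $\cosh^{-2}$ is integrable, the estimate follows from Gronwall's lemma.
  The second claim follows from Sturm's comparison theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wave}]
  The phase $x-ty$ is transported by $v_*$, and the vorticity is
  $-1+(1+t^2)z'\cos(x-ty)$. Hence the temperature equation holds, and the
  vorticity equation is the ODE for $z$. The $x$-average of the horizontal
  momentum equation holds as well, so the pressure is periodic. The bounds follow
  from Lemma \ref{lem:ode} with $t_*=0$ and from differentiating the ODE.
\end{proof}

\subsection{Lagrangian Unknowns}
Let $X(t,a)$, $a\in\Omega$, solve $\dot X=v(t,X)$. We label the particles so that
$\theta(t,X(t,a))=\alpha a_2$, and write
\begin{align*}
  X=(a_1+ta_2,a_2)+U,\qquad U=(\chi,\zeta),\qquad B=\nabla X=B_0+\nabla U .
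\end{align*}
Multiply $\ddot X=-(\nabla p)\circ X+\alpha a_2e_2$ by $B^\top$ and note that
$a_2\nabla X_2+\zeta e_2$ is a gradient. This turns \eqref{eq:B} into
\begin{align}
  \label{eq:lag}
  B^\top\ddot X+\alpha\zeta e_2\ \text{ is a gradient},\qquad
  \det B=J(a)\ \text{ is independent of }t .
\end{align}
For an arbitrary map $X$ we define
\begin{align}
  \label{eq:K}
  K=(\alpha e_2\otimes e_2-\ddot B^\top)B,\quad\text{so that}\quad
  K_{21}-K_{12}=\curl(B^\top\ddot X+\alpha\zeta e_2).
\end{align}
Thus $K$ is symmetric for solutions of \eqref{eq:lag}. With
\begin{align}
  \label{eq:pair}
  \sB=J^{-1/2}B,\qquad \sK=\tfrac12J^{-1}(K+K^\top)
\end{align}
we introduce the operator
\begin{align}
  \label{eq:L}
  \cL w=\sB^\top\dt^2(\sB w)+\sK w .
\end{align}
Note that $\cL$ contains no spatial derivatives.

\begin{lemma}
  \label{lem:lag}
  Let $X$ solve \eqref{eq:lag}. Given $w\in C^2([0,T];\cH)$ and a time
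  independent $\sigma\in L^2$, define $(u,\vartheta)$ by
  \begin{align*}
    u\circ X=J^{-1}B\dot w,\qquad
    \vartheta\circ X=J^{-1/2}\sigma-\alpha J^{-1}w_2 .
  \end{align*}
  Then $\|u\|=\|\sB\dot w\|$, and $(u,\vartheta)$ solves \eqref{eq:lin} if and
  only if
  \begin{align}
    \label{eq:w}
    \PP(\cL w-\sigma\sB^\top e_2)=0 .
  \end{align}
  Every $L^2$ solution of \eqref{eq:lin} has this form, and one may require $w$
  to vanish at any one given time.
\end{lemma}

\begin{proof}
  By the Piola identity, $u$ is divergence free if and only if
  $JB^{-1}u\circ X$ is. We have $(\nabla v)\circ X=\dot BB^{-1}$ and
  $B^\top(\nabla\theta)\circ X=\alpha e_2$. So the temperature equation reads
  $\dt(\vartheta\circ X)=-\alpha J^{-1}\dot w_2$. The velocity equation,
  multiplied by $B^\top$, reads
  \begin{align*}
    J^{-1}B^\top(B\ddot w+2\dot B\dot w+\alpha w_2e_2)+\nabla(p\circ X)
    =\sigma\sB^\top e_2 .
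  \end{align*}
  This is \eqref{eq:w}, because
  $B^\top\ddot B+K^\top=\alpha B^\top(e_2\otimes e_2)$ and $K=K^\top$. For the
  last claim, let $w$ be a time integral of $JB^{-1}u\circ X$.
\end{proof}

For the traveling wave we have
\begin{align}
  \label{eq:waveX}
  U_*=z(t)\sin a_1\,(t,1),\qquad
  B=B_0\begin{pmatrix}1&0\\z\cos a_1&1\end{pmatrix},\qquad J=1 .
\end{align}
Here $x-ty=a_1$ and $y=a_2+z\sin a_1$, so frequency $\xi$ in $y$ corresponds to
frequency $\xi$ in $a_2$.

The lower bounds use the following short wave ansatz around the wave. For
$k\in\Z\setminus\{0\}$, $d=(-\xi/k,1)$ and a function $b(t,a_1)$, let
\begin{align}
  \label{eq:ansatz}
  w=(ik)^{-1}\nabla^\perp\big(b\,e^{i(ka_1+\xi a_2)}\big)
  =\big(bd+(ik)^{-1}\p_1b\,e_2\big)e^{i(ka_1+\xi a_2)} .
\end{align}
At frequency $\xi$ we have $\|\PP F\|\le|\xi|^{-1}\|\curl F\|$. Therefore
\begin{align}
  \label{eq:wkb}
  \|\PP\cL w\|\le\frac{|k|}{|\xi|}\,\|\cL_{d,k}b\|,\qquad
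  \cL_{d,k}=\Big(d+\frac{e_2\p_1}{ik}\Big)\cdot\cL\Big(d+\frac{e_2\p_1}{ik}\Big).
\end{align}
The part of $\cL_{d,k}$ without negative powers of $k$ is
\begin{align*}
  \cL_db=\dt\big(|Bd|^2\dot b\big)+\alpha(Bd)_2\,b .
\end{align*}

\section{Absence of Echo Chains}
\label{sec:echo}

\subsection{The Toy Model Revisited}
This subsection is motivation only and is not used in the proofs. In the toy
models of \cite{BBCZD,Zi}, the mode $(k,\xi)$ forces its neighbors through the
time integral of its vertical velocity over the resonant interval
$|\tau|\lesssim\xi/k^2$. The models estimate the integrand in absolute value.
But the integral is the net vertical displacement, which is proportional to the
increment of $b$ in \eqref{eq:ode}. By Lemma \ref{lem:ode}, at both ends of the
interval $b$ is smaller than its peak by a factor $(\xi/k^2)^{-1/2}$: buoyancy
returns the particles to their level. This cancels the factor $(\xi/k^2)^{1/2}$
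that the models gain at each resonance. In a homogeneous fluid there is no such
restoring force.

In Lagrangian unknowns the cancellation is built in. What remains is to control
coefficients that differ from those of Couette flow by the relative amount
$\epsilon\lambda^{1/2}$. For a shear flow $U(y)$, Howard \cite{Ho} divides the
stream function of a normal mode by $(U-c)^{1/2}$. Since $U-c$ is proportional to
the symbol of the material derivative, the analogue here is half an integration
in time along particle paths.

\subsection{Upper Bounds}

\begin{defi}
  A pair of real matrix fields $\sB\in C^4([0,T];L^\infty)$ and
  $\sK=\sK^\top\in C^2([0,T];L^\infty)$ is \emph{$\eta$-admissible} if, pointwise,
  \begin{align*}
    |D^{-1}\dt^j(\sB-B_0)\,D|&\le\eta\lambda^{1/2-j}\qquad(j\le4),\\
    |D\,\dt^j(\sK-\alpha e_2\otimes e_2)\,D|&\le\eta\lambda^{1/2-j}\qquad(j\le2).
  \end{align*}
  We write $\eta_T=\eta(1+T)^{1/2}$.
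\end{defi}

Suppose that $\epsilon^2(1+T)\le1$, that $|J-1|\lesssim\epsilon$, and that for
$j\le4$
\begin{align}
  \label{eq:admU}
  |\dt^j\p_1\chi|+\lambda^{-1}|\dt^j\p_2\chi|+\lambda|\dt^j\p_1\zeta|
  +|\dt^j\p_2\zeta|\lesssim\epsilon\lambda^{1/2-j}.
\end{align}
Then the pair \eqref{eq:pair} is $C\epsilon$-admissible. For $\sB$ this is
immediate. For $\sK$ use \eqref{eq:K} and
$D\ddot B^\top BD=(\ddot BD)^\top(BD)$. By Lemma \ref{lem:wave}, this applies in
particular to the wave \eqref{eq:waveX}.

\begin{proposition}
  \label{prop:key}
  There is $\eta_0=\eta_0(\alpha)>0$ such that the following holds. Let
  $(\sB,\sK)$ be $\eta$-admissible with $\eta_T\le\eta_0$, and let $\cL$ be given
  by \eqref{eq:L}. If $\sigma\in L^2$ and $w\in C^2([0,T];\cH)$ solve
  \eqref{eq:w}, then on $[0,T]$
  \begin{align*}
    \|\sB\dot w\|+\|w\|_t\lesssim\lambda^{1/2}E_0,\qquad
    E_0:=\|w(0)\|+\|\dot w(0)\|+\|\sigma\| .
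  \end{align*}
\end{proposition}

The proof only uses that $\cH$ is a closed subspace of $L^2$ which does not
depend on time. It therefore also applies at each fixed frequency $\xi$.

\begin{proof}
  \emph{Step 1: Preliminaries.} Write $\cL=\sG\dt^2+\sN\dt+\sM$ with
  \begin{align*}
    \sG=\sB^\top\sB,\qquad \sN=2\sB^\top\dot\sB,\qquad \sM=\sB^\top\ddot\sB+\sK .
  \end{align*}
  A subscript $0$ denotes the same matrices for the pair
  $(B_0,\alpha e_2\otimes e_2)$. For small $\eta_0$ the matrix $D^{-1}\sB D$ has a
  bounded inverse. Hence
  \begin{align}
    \label{eq:Bbounds}
    |\dt^j\sB\,D|\lesssim\lambda^{1-j},\qquad
    |\dt^j(\sB-B_0)\,D|\le\eta\lambda^{3/2-j},\qquad
    \|w\|_t\lesssim\|\sB w\| .
  \end{align}
  By the product rule, for $j\le4$, $j\le3$ and $j\le2$ respectively,
  \begin{align}
    \label{eq:GNM}
    \begin{gathered}
      |D\dt^j(\sG-\sG_0)D|\lesssim\eta\lambda^{5/2-j},\qquad
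      |D\dt^j(\sN-\sN_0)D|\lesssim\eta\lambda^{3/2-j},\\
      |D\dt^j(\sM-\sM_0)D|\lesssim\eta\lambda^{1/2-j}.
    \end{gathered}
  \end{align}
  If $\PP(\cL w-F)=0$, then testing with $\ddot w\in\cH$ and using
  \eqref{eq:Bbounds} gives
  \begin{align}
    \label{eq:ddw}
    \|\sB\ddot w\|\lesssim\|\sB\dot w\|+\|w\|_t+\|DF\| .
  \end{align}
  By Gronwall's lemma this proves the proposition for $t\le1$. Since $\PP\sG$ is
  invertible on $\cH$, the equation also shows that $w\in C^3([0,T];\cH)$.

  Let $\varphi$ be a smooth function with $\varphi=0$ for $t\le\frac12$ and
  $\varphi=1$ for $t\ge1$. We replace $w$ by $\varphi w$ and extend it by zero to
  $t<0$. The new $w$ solves $\PP(\cL w-F)=0$. Here $F$ is the sum of
  $\varphi\sigma\sB^\top e_2$ and a term that is supported in $[\frac12,1]$ and is
  $O(E_0)$ in $C^1_tL^2$. Thus
  \begin{align}
    \label{eq:F}
    \|F_1\|+t\|\dot F_1\|\lesssim(\eta\lambda^{-1/2}+1_{t\le1})E_0,\qquad
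    \|F_2\|+t\|\dot F_2\|\lesssim E_0 .
  \end{align}
  In particular $\|DF\|\lesssim E_0$.

  \emph{Step 2: Half an integration.} Let
  \begin{align*}
    If(t)=\frac1{\sqrt\pi}\int_0^t\frac{f(s)}{\sqrt{t-s}}\,ds,\qquad h=Iw .
  \end{align*}
  The operator $I$ commutes with $\PP$. It commutes with $\dt$ on functions that
  vanish near $t=0$, and $I^2f=\int_0^tf$. So $h$ takes values in $\cH$, and
  $w=I\dot h$. For a matrix function $\mathsf b$, Fubini's theorem gives
  \begin{align}
    \label{eq:abel}
    I(\mathsf b\,If)(t)=\int_0^t\!\!\int_0^1\mathsf b(r)f(s)\,d\nu(\rho)\,ds,
    \qquad r=\rho s+(1-\rho)t,
  \end{align}
  where $d\nu=\pi^{-1}(\rho(1-\rho))^{-1/2}d\rho$. This probability measure has
  first moment $\frac12$ and second moment $\frac38$. We apply \eqref{eq:abel} to
  $\cL w=\sG I\dt^3h+\sN I\ddot h+\sM I\dot h$ and integrate by parts in $s$,
  using $\p_sr=\rho$. The result is
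  \begin{align}
    \label{eq:half}
    I\cL w=\sG\ddot h+(\sN-\tfrac12\dot\sG)\dot h+\sV h+\mathcal Rh,
  \end{align}
  where
  \begin{align*}
    \sV&=\sM-\tfrac12\dot\sN+\tfrac38\ddot\sG
    =\sK-\tfrac14\dot\sB^\top\dot\sB
    +\tfrac38(\ddot\sB^\top\sB+\sB^\top\ddot\sB),\\
    \mathcal Rh(t)&=\int_0^t\!\!\int_0^1\sR_\rho(r)h(s)\,d\nu\,ds,\qquad
    \sR_\rho=-\rho^3\dt^3\sG+\rho^2\ddot\sN-\rho\dot\sM .
  \end{align*}
  The matrix $\sV$ is symmetric, and the symmetric part of $\sN-\frac12\dot\sG$
  equals $\frac12\dot\sG$. For the pair $(B_0,\alpha e_2\otimes e_2)$ we have
  $\sR_\rho=0$ and
  \begin{align*}
    \sV_0=(\alpha-\tfrac14)\,e_2\otimes e_2 .
  \end{align*}
  Hence \eqref{eq:GNM} yields
  \begin{align}
    \label{eq:VR}
    \lambda^{-1}|D(\sV-\sV_0)D|+|D\dot\sV D|+|D\sR_\rho D|
    +\lambda|D\dot\sR_\rho D|\lesssim\eta\lambda^{-1/2}.
  \end{align}

  \emph{Step 3: The energy estimate.} Define
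  \begin{align*}
    E=\sup_{[0,T]}\lambda^{-1/2}\big(\|\sB\dot h\|+\|h\|_t\big),\qquad
    [\Psi]=\sup_{[0,T]}\big(\lambda^{-1/2}\|D\Psi\|
    +\lambda^{1/2}\|D\dot\Psi\|\big).
  \end{align*}
  An integration by parts in time shows that
  \begin{align}
    \label{eq:pairing}
    \Big|\int_0^t\langle\Psi,\dot h\rangle\Big|\lesssim\lambda(t)\,[\Psi]\,E .
  \end{align}
  We claim that
  \begin{align}
    \label{eq:claim}
    [IF]\lesssim E_0,\qquad [\mathcal Rh]\lesssim\eta_TE .
  \end{align}
  For the first bound note that $I1\lesssim\lambda^{1/2}$ and
  $I(\eta\lambda^{-1/2}+1_{t\le1})\lesssim\lambda^{-1/2}$. It then follows from
  \eqref{eq:F}, the identity $t\dt IF=I(t\dot F+\frac12F)$, and the fact that
  $IF=0$ for $t\le\frac12$.

  For the second bound let $s\le r\le t$. Then
  $\|D(r)^{-1}h(s)\|\le\lambda(r)^{1/2}E$ and
  $|D(t)D(r)^{-1}|=\lambda(t)/\lambda(r)$. Moreover
  $(1-\rho)\lambda(t)\le\lambda(r)$. So \eqref{eq:VR} gives
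  \begin{align*}
    \|D(t)\sR_\rho(r)h(s)\|\lesssim\eta E\frac{\lambda(t)}{\lambda(r)},\qquad
    (1-\rho)\|D(t)\dot\sR_\rho(r)h(s)\|\lesssim\frac{\eta E}{\lambda(r)} .
  \end{align*}
  We also have
  \begin{gather*}
    \dt\mathcal Rh=\int_0^1\sR_\rho(t)h(t)\,d\nu
    +\int_0^t\!\!\int_0^1(1-\rho)\dot\sR_\rho(r)h(s)\,d\nu\,ds,\\
    \int_0^t\!\!\int_0^1\frac{d\nu\,ds}{\lambda(r)}
    =\frac2\pi\int_0^t\frac1{1+r}\sqrt{\frac r{t-r}}\,dr\le2 .
  \end{gather*}
  Hence $\|D\mathcal Rh\|\lesssim\eta\lambda E$ and
  $\|D\dt\mathcal Rh\|\lesssim\eta E$, which proves \eqref{eq:claim}.

  Now we test $\PP(I\cL w-IF)=0$ with $\dot h\in\cH$. By \eqref{eq:half},
  \begin{align*}
    \frac d{dt}\big(\|\sB\dot h\|^2+\langle\sV h,h\rangle\big)
    =\langle\dot\sV h,h\rangle
    +2\operatorname{Re}\langle IF-\mathcal Rh,\dot h\rangle .
  \end{align*}
  Integrating and using \eqref{eq:VR}--\eqref{eq:claim}, we find
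  \begin{align*}
    \|\sB\dot h\|^2+(\alpha-\tfrac14)\|h_2\|^2\lesssim\lambda E_1^2,\qquad
    E_1^2:=\eta_TE^2+E_0E .
  \end{align*}
  To control $h_1$ we use the identities
  \begin{align*}
    \dt(\sB h)=\sB\dot h+h_2e_1+(\dot\sB-\dot B_0)h,\qquad
    h_1=(\sB h)_1-th_2-((\sB-B_0)h)_1 .
  \end{align*}
  By \eqref{eq:Bbounds} they imply $\|h_1\|\lesssim\lambda^{3/2}(E_1+\eta_TE)$.
  Altogether $E\lesssim\eta_T^{1/2}E+(E_0E)^{1/2}$. For small $\eta_0$ we
  conclude that $E\lesssim E_0$.

  \emph{Step 4: Return to $w$.} We split $w=I\dot h$ at $s=t-1$ and integrate by
  parts:
  \begin{align*}
    \sqrt\pi\,w(t)=\int_{t-1}^t\frac{\dot h(s)}{(t-s)^{1/2}}\,ds+h(t-1)
    -\frac12\int_{-\infty}^{t-1}\frac{h(s)}{(t-s)^{3/2}}\,ds .
  \end{align*}
  We have $\|\cdot\|_t\le\|\cdot\|_s$ for $0\le s\le t$, and
  $\|\dot h\|_s\lesssim\|\sB\dot h\|$. It follows that
  $\|w\|_t\lesssim\lambda^{1/2}E_0$.

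  Next let $q=\sB w$ and $\Upsilon=\dt Iq$. By \eqref{eq:abel} and one integration
  by parts,
  \begin{align*}
    \Upsilon=\sB\dot h+\tfrac12\dot\sB h
    -\int_0^t\!\!\int_0^1\rho(1-\rho)\ddot\sB(r)h(s)\,d\nu\,ds .
  \end{align*}
  Here $\|\ddot\sB(r)h(s)\|\le\eta E$, and so
  $\|\Upsilon\|\lesssim\lambda^{1/2}E_0$. Since $q=I\Upsilon$, we obtain
  $\|q(t)-q(t-\ell)\|\lesssim\ell^{1/2}\lambda^{1/2}E_0$ for $0<\ell<1$. By
  \eqref{eq:Bbounds} and \eqref{eq:ddw} we have
  $\|\ddot q\|\lesssim\|\dot q\|+\lambda^{1/2}E_0$. Taylor's formula thus gives
  \begin{align*}
    \sup_{[0,T]}\lambda^{-1/2}\|\dot q\|\lesssim\ell^{-1/2}E_0
    +\ell\sup_{[0,T]}\lambda^{-1/2}\|\dot q\| .
  \end{align*}
  We fix $\ell$ small and absorb the last term. Finally,
  $\sB\dot w=\dot q-\dot\sB w$ and $\|\dot\sB w\|\lesssim\|w\|_t$.
\end{proof}

The Hamiltonian structure lets us pass to other initial times and to general
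source terms.

\begin{lemma}
  \label{lem:duhamel}
  Let $\sK$ be symmetric and bounded, $|\sB|+|\sB^{-1}|\lesssim\lambda$ and
  $|\dot\sB|\lesssim1$. Suppose that the solution operator
  $\Sigma(t):(w,\dot w)(0)\mapsto(w,\dot w)(t)$ of $\PP\cL w=0$ has norm at most
  $P$ on $\cH\times\cH$ for all $t\le T$. Then for $0\le s\le t\le T$ and every
  $w\in C^2([s,t];\cH)$,
  \begin{align*}
    \|(w,\dot w)(t)\|\lesssim(1+T)^5P^2
    \Big(\|(w,\dot w)(s)\|+\sup_{[s,t]}\|\PP\cL w\|\Big).
  \end{align*}
  Under the assumptions of Proposition \ref{prop:key} one may take
  $P\lesssim(1+T)^{3/2}$.
\end{lemma}

\begin{proof}
  Let $\sA=\sB^\top\dot\sB-\dot\sB^\top\sB$. Then $\cL=\dt\sG\dt+\sA\dt+\sM$ and
  $\sM-\sM^\top=\dot\sA$. Hence, for two solutions $w,\tilde w$ of $\PP\cL w=0$,
  the quantity
  \begin{align*}
    \langle\sG\dot w+\sA w,\tilde w\rangle-\langle\sG w,\dot{\tilde w}\rangle
  \end{align*}
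  is constant. In other words $\Sigma(t)^*\mathcal J_t\Sigma(t)=\mathcal J_0$,
  where $\mathcal J_t(w,\dot w)=(\PP(\sG\dot w+\sA w),-\PP\sG w)$. Since
  $\|\mathcal J_t\|\lesssim\lambda^2$ and $\|\mathcal J_0^{-1}\|\lesssim1$, we get
  $\|\Sigma(t)^{-1}\|\lesssim\lambda^2P$. The estimate now follows from Duhamel's
  formula and $\|(\PP\sG)^{-1}\|\lesssim\lambda^2$. The last claim follows from
  Proposition \ref{prop:key} and \eqref{eq:Bbounds}.
\end{proof}

\subsection{The Long Time Regime and Lower Bounds}
Fix $\xi\ne0$ and put $p_k=k^2+(\xi-kt)^2$. In the coordinates $(x-ty,y)$, let
$Y_k\in\C^2$ consist of the component of $\hat u_k$ along the unit vector
$p_k^{-1/2}(kt-\xi,k)$ and of $\alpha^{-1/2}\hat\vartheta_k$. The $\ell^2$ norm of
$Y$ is the energy norm.

\begin{lemma}
  \label{lem:euler}
  Consider \eqref{eq:lin} around a wave of size at most $\epsilon$, for times
  with $\epsilon^2\lambda\lesssim1$. It takes the form
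  $\dot Y=\mathcal A_\xi(t)Y$, where $\mathcal A_\xi$ couples only neighboring
  values of $k$, depends continuously on $\xi\neq0$, and has norm
  $\lesssim1+|\xi|$. Moreover,
  \begin{align}
    \label{eq:late}
    \frac d{dt}\|Y\|\lesssim\epsilon\lambda^{-1/2}\|Y\|
    +\big\|1_{\{k\ne0,\ |k|t<2|\xi|\}}Y\big\| .
  \end{align}
\end{lemma}

\begin{proof}
  In these coordinates $\dt+v_*\cdot\nabla$ becomes $\dt+i\xi z'\sin x$. The
  entries of $\nabla v_*$ and $\nabla\theta_*$ are bounded trigonometric
  polynomials of degree one in $x$. This gives the first claim.

  The wave depends on space only through $x-ty$, so $u$ acts on it only through
  $u_1-tu_2$. The Fourier coefficients of this function have modulus
  $|\xi|p_k^{-1/2}|\hat u_k|$. Since
  $|z|+\lambda|z'|\lesssim\epsilon\lambda^{-1/2}$, the energy identity gives
  \begin{align*}
    \frac12\frac d{dt}\|Y\|^2\le\sum_k\frac{k(\xi-kt)}{p_k}|\hat u_k|^2
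    +C\epsilon\lambda^{-1/2}\|Y\|
    \Big(\sum_k\frac{\xi^2}{p_k}|\hat u_k|^2\Big)^{1/2}.
  \end{align*}
  If $k=0$ or $|k|t\ge2|\xi|$, then $k(\xi-kt)\le0$ and $\xi^2\le p_k$. For the
  remaining $k$ we use $|k(\xi-kt)|\le p_k$ and $\xi^2\le\lambda^2p_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
  For small $\delta$ and $\epsilon_0$, the wave satisfies the assumptions of
  Proposition \ref{prop:key} with $T=\delta\epsilon^{-2}$. By Lemma
  \ref{lem:lag} we get $\|S_\xi(t)\|\lesssim\lambda^{1/2}$. For $t\ge2|\xi|$ the
  last term in \eqref{eq:late} vanishes, and
  $\int_0^T\epsilon\lambda^{-1/2}\,dt\lesssim1$. This proves \eqref{eq:main1}. By
  Plancherel's theorem and continuity, $\|S(t)\|=\sup_{\xi\neq0}\|S_\xi(t)\|$. So
  the upper bound in \eqref{eq:main2} holds as well.

  For the lower bound fix $t_1\in(0,T]$ and let $\xi=kt_1$, so that
  $d=(-t_1,1)$. Let $\tilde b(t,a_1)$ solve $\cL_d\tilde b=0$ with
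  $\tilde b(0)=0$ and $\dt\tilde b(0)=1$. Use \eqref{eq:ansatz} with
  $b=\beta(a_1)\tilde b$, where $\beta$ is smooth. By \eqref{eq:wkb},
  $\|\PP\cL w\|\to0$ as $k\to\infty$ with everything else fixed. Lemmas
  \ref{lem:duhamel} and \ref{lem:lag} (with $\sigma=0$) then give
  \begin{align*}
    \|S(t_1)\|^2\ge
    \frac{\int\beta^2\big(|Bd|^2|\dt\tilde b|^2+\alpha|\tilde b|^2\big)(t_1)\,da_1}
    {\int\beta^2\big(|Bd|^2|\dt\tilde b|^2+\alpha|\tilde b|^2\big)(0)\,da_1}.
  \end{align*}
  We let $\beta$ concentrate at $a_1=\pi/2$. There $B=B_0$, and $\cL_d\tilde b=0$
  is \eqref{eq:ode} with $t_*=t_1$ and $r=0$. The expression in brackets is
  comparable to $\mathcal M^2/\langle\tau\rangle$. By Lemma \ref{lem:ode} the
  limit of the quotient is therefore comparable to $1+t_1$.
\end{proof}

If $z=0$, the same computation applies to the single mode $(k,\xi)$ with $\xi/k$
between $\frac12\min(t,|\xi|)$ and $\min(t,|\xi|)$. This gives the lower bound
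for Couette flow stated in the introduction.

The unknowns $(Z,Q)$ of \cite{BBCZD,Zi} satisfy
$\|(Z,Q)\|\approx\|\langle k\rangle^{1/2}p_k^{1/4}Y_k\|_{\ell^2}$.

\begin{cor}
  \label{cor:ZQ}
  In the setting of Theorem \ref{thm:lin}, at every frequency $|\xi|\ge1$,
  \begin{align*}
    \|(Z,Q)(t)\|\lesssim(1+t)^{12}|\xi|^{2}\,\|(Z,Q)(0)\| .
  \end{align*}
\end{cor}

\begin{proof}
  By Lemmas \ref{lem:lag} and \ref{lem:duhamel}, the solution operator for $Y$
  from time $s$ to time $t\ge s$ has norm $\lesssim\lambda(t)^{10}$. The
  commutator of $\mathcal A_\xi$ with multiplication by $k$ has norm
  $\lesssim|\xi|$. So Duhamel's formula and \eqref{eq:main1} give
  $\|\langle k\rangle Y(t)\|\lesssim\lambda^{23/2}|\xi|\,\|\langle k\rangle Y(0)\|$.
  It remains to use
  $\langle k\rangle\lesssim p_k^{1/2}\lesssim\langle k\rangle\lambda|\xi|$.
\end{proof}

\section{The Nonlinear Problem}
\label{sec:nl}

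In this section $T=\delta\epsilon^{-2}$ with $\delta\le\frac12$, and $\epsilon$
is small. We solve \eqref{eq:lag} in two steps. An iteration that loses
derivatives gives an approximate solution of high order. Proposition
\ref{prop:key} then controls the remainder, with a loss of powers of $T$ but not
of derivatives.

Write $U=U_*+V$. We choose $X(0,a)=(a_1,a_2+\zeta(0,a))$ with
$\theta(0,X(0,a))=\alpha a_2$. The data $V^0=V(0)$ and $V^1=\dot V(0)$ are then
given by
\begin{align*}
  V^0=\big(0,-\alpha^{-1}\vartheta^{in}\circ X(0)\big),\qquad
  V^1=(V^0_2,0)+u^{in}\circ X(0).
\end{align*}
The first relation determines $V^0$ by the implicit function theorem. The usual
composition estimates give $\|(V^0,V^1)\|_{H^N}\lesssim\epsilon$. The Jacobian is
$J=1+\di V^0$.

Define
\begin{align*}
  \mathcal B(U,\tilde U)
  &=\big(-(\nabla U)^\top\dt^2\tilde U,\ \chi\nabla^\perp\tilde\zeta\big),\\
  (F(V),\Gamma(V))&=\mathcal B(U_*,V)+\mathcal B(V,U_*)+\mathcal B(V,V).
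\end{align*}
We have $\det B=1+\di(B_0^{-1}U-\chi\nabla^\perp\zeta)$, and $U_*$ solves
\eqref{eq:lag}. So \eqref{eq:lag} follows from the system
\begin{align}
  \label{eq:sys}
  \PP\big(B_0^\top\ddot V+\alpha V_2e_2-F\big)=0,\qquad
  \PP^\perp\big(B_0^{-1}V-V^0-\Gamma\big)=0
\end{align}
with $F=F(V)$ and $\Gamma=\Gamma(V)$.

We call $\Gamma$ \emph{compatible} with the data if the second equation and its
time derivative hold at $t=0$. For every $V$ with the above data, $\Gamma(V)$ is
compatible. Indeed, the divergence of $B_0^{-1}V-V^0-\Gamma(V)$ is $\det B-J$,
which vanishes to second order at $t=0$ because $\di v(0)=0$.

\subsection{Approximate Solutions}
We use the weighted norms
\begin{align*}
  |q|_{s,\beta}=\max_{j\le4}\ \sup_{[0,T]}\lambda^{j-\beta}
  \big(\lambda^{1/2}\|\dt^jq_{\ne}\|_{H^s}+\|\dt^jq_=\|_{H^s}\big).
\end{align*}
Let $|q|'_{s,\beta}$ be the same expression with $j\le2$, and put
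\begin{align*}
  \|V\|_{\cX^s}&=|V_1|_{s,1}+|V_2|_{s,0},\\
  \|(F,\Gamma)\|_{\cY^s}&=|F_{\ne}|'_{s,0}+|(F_1)_=|'_{s,-1}
  +|\Gamma_{\ne}|_{s,1}+|(\Gamma_2)_=|_{s,0}.
\end{align*}
The averages $(F_2)_=$ and $(\Gamma_1)_=$ do not enter \eqref{eq:sys}.

For $s\ge2$ we have
$|q\tilde q|_{s,\beta+\tilde\beta}\lesssim_s|q|_{s,\beta}|\tilde q|_{s,\tilde\beta}$.
If one factor has zero average, the average of the product gains a factor
$\lambda^{-1}$. This gain applies to $(F_1)_=$ and $(\Gamma_2)_=$, since there one
factor carries the derivative $\p_1$. Hence, for $s\ge3$,
\begin{align}
  \label{eq:bil}
  \|\mathcal B(U,\tilde U)\|_{\cY^{s-1}}
  \lesssim_s\|U\|_{\cX^s}\|\tilde U\|_{\cX^s}.
\end{align}
If one argument is $U_*$, we measure it with $W^{s,\infty}$ in place of $H^s$.
Then \eqref{eq:bil} remains true, and the norm of $U_*$ is $\lesssim_s\epsilon$
by Lemma \ref{lem:wave}.

\begin{lemma}
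  \label{lem:approx}
  There is an absolute constant $n_1\in\N$ with the following property. Given
  data $(V^0,V^1)$ and given $F,\Gamma$ with $\Gamma$ compatible, the linear
  system \eqref{eq:sys} has a unique solution, and
  \begin{align*}
    \|V\|_{\cX^s}\lesssim_s\|(V^0,V^1)\|_{H^{s+n_1}}
    +\log(2+T)\,\|(F,\Gamma)\|_{\cY^{s+n_1}} .
  \end{align*}
\end{lemma}

\begin{proof}
  For the averages the system reads $(\ddot V_1)_==(F_1)_=$ and
  $(V_2)_==(V^0_2+\Gamma_2)_=$, and the bounds are immediate. At frequency
  $(k,\xi)$ with $k\ne0$, let $\tau=t-\xi/k$ and
  $\hat g=(\hat V^0+\hat\Gamma)\cdot(1,\xi/k)$. The system is
  \begin{align*}
    \tau\dt^2\hat V_1+\dt^2\hat V_2+\alpha\hat V_2=\hat F_2-\frac\xi k\hat F_1,
    \qquad \hat V_1=\tau\hat V_2+\hat g .
  \end{align*}
  Thus $\hat V_2$ solves \eqref{eq:ode} with
  $r=\hat F_2-\frac\xi k\hat F_1-\tau\dt^2\hat g$. Compatibility ensures that
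  $\hat V_1$ has the prescribed data.

  Both $\langle\tau\rangle/\lambda$ and its reciprocal are
  $\lesssim\langle\xi\rangle$. In the rest of the proof we allow the loss of a
  fixed power of $\langle\xi\rangle$ in each estimate. For $j\le2$, the Sobolev
  norm of $\dt^jr$ is then at most $\lambda^{-1/2-j}\|(F,\Gamma)\|_{\cY}$. Lemma
  \ref{lem:ode} and Minkowski's inequality bound $\lambda^{1/2+j}\dt^jV_2$ for
  $j\le1$. The logarithm comes from $\int_0^T\lambda^{-1}dt$. The equation and its
  first two time derivatives give the same bound for $j=2,3,4$. The bounds for
  $V_1$ follow from $\hat V_1=\tau\hat V_2+\hat g$.
\end{proof}

Let $V^{[0]}$ be $V^0+tV^1$ multiplied by a cutoff that equals $1$ near $t=0$ and
vanishes for $t\ge1$. Let $V^{[j+1]}$ solve \eqref{eq:sys} with the data
$(V^0,V^1)$ and the sources $F(V^{[j]})$, $\Gamma(V^{[j]})$. Fix $m\ge4$, to be
chosen below, and let $N=10+(n_1+1)m$ and $s_j=N-(n_1+1)j$. By \eqref{eq:bil},
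Lemma \ref{lem:approx} and induction, for small $\epsilon$ and $1\le j\le m$,
\begin{align*}
  \|V^{[j]}\|_{\cX^{s_j}}\lesssim_m\epsilon,\qquad
  \|V^{[j]}-V^{[j-1]}\|_{\cX^{s_j}}
  \lesssim_m\epsilon\big(\epsilon\log(2+T)\big)^{j-1}.
\end{align*}

We put $\bar V=V^{[m]}$, and a bar denotes quantities computed from
$\bar U=U_*+\bar V$. Let $r^F$ and $r^\Gamma$ be the left-hand sides of the two
nonlinear equations \eqref{eq:sys}, evaluated at $\bar V$. They are the
projections of $F(V^{[m-1]})-F(V^{[m]})$ and
$\Gamma(V^{[m-1]})-\Gamma(V^{[m]})$. So, for small $\epsilon$,
\begin{align}
  \label{eq:res}
  \|\bar V\|_{\cX^{10}}\lesssim_m\epsilon,\qquad
  \|r^F\|_{C^2_tH^4}+\|r^\Gamma\|_{C^4_tH^4}\le\epsilon^{m/2}.
\end{align}
Moreover $r^\Gamma(0)=\dot r^\Gamma(0)=0$.

\subsection{The Remainder}
By \eqref{eq:res}, $\bar U$ satisfies \eqref{eq:admU}. We define $(\sB,\sK)$ by
\eqref{eq:pair} from $\bar B$, $\bar K$ and the exact Jacobian $J$. If $\delta$
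is small, depending on $\alpha$ and $m$, then Proposition \ref{prop:key} applies
to this pair. Let $\mathcal W$ be the space of $W\in C^4([0,T];H^3)$ with
$W(0)=\dot W(0)=0$.

\begin{lemma}
  \label{lem:high}
  There is an absolute constant $n_2\in\N$ with the following property. For all
  $\Phi=\PP\Phi\in C^2_tH^3$ and $\Psi=\PP^\perp\Psi\in\mathcal W$ there is a
  unique $W\in\mathcal W$ with $\PP\cL W=\Phi$ and $\PP^\perp W=\Psi$, and
  \begin{align*}
    \|W\|_{C^4_tH^3}\lesssim_m(1+T)^{n_2}
    \big(\|\Phi\|_{C^2_tH^3}+\|\Psi\|_{C^4_tH^3}\big).
  \end{align*}
\end{lemma}

\begin{proof}
  The coefficients of $\cL$ are $\lesssim_m(1+T)^2$ in $C^2_tW^{3,\infty}$. The
  function $w=\PP W$ has to solve $\PP\cL w=\Phi-\PP\cL\Psi$ with zero data, which
  is a linear ODE in $\cH$. Lemma \ref{lem:duhamel} bounds $w$ and $\dot w$ in
  $L^2$. Since $\|(\PP\sG)^{-1}\|\lesssim\lambda^2$, the equation and its first
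  two time derivatives then bound $w$ in $C^4_tL^2$.

  Spatial derivatives commute with $\PP$. For a multi-index $\beta$ with
  $|\beta|\le3$, the commutator $[\p^\beta,\cL]w$ involves at most $|\beta|-1$
  spatial derivatives of $w$, $\dot w$ and $\ddot w$. So we may apply the $L^2$
  bound to $\p^\beta w$ by induction on $|\beta|$, justified by difference
  quotients. Each of these finitely many steps costs a fixed power of $1+T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
  \emph{Step 1: Existence.} We look for $V=\bar V+R$ with $R=J^{-1}\bar BW$ and
  $W\in\mathcal W$. Modulo gradients,
  $(\nabla R)^\top\dt^2\bar U=-(\dt^2\bar B)^\top R$. Modulo divergence free
  fields,
  \begin{align*}
    B_0^{-1}R-R_1\nabla^\perp\bar\zeta-\bar\chi\nabla^\perp R_2
    =\adj(\bar B)R=J^{-1}(\det\bar B)\,W .
  \end{align*}
  We also have $\det\bar B=J+\di r^\Gamma$. By \eqref{eq:K}, the antisymmetric
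  part $K^a$ of $\bar K$ has the off-diagonal entries $\pm\frac12\curl r^F$. So
  the nonlinear system \eqref{eq:sys} is equivalent to
  \begin{align}
    \label{eq:fix}
    \begin{split}
      \PP\cL W&=-\PP\big(r^F+J^{-1}K^aW+(\nabla R)^\top\ddot R\big),\\
      \PP^\perp W&=-\PP^\perp\big(r^\Gamma+J^{-1}(\di r^\Gamma)W
      -R_1\nabla^\perp R_2\big).
    \end{split}
  \end{align}

  The quadratic terms lose no derivative. Indeed,
  $\curl((\nabla R)^\top\tilde R)$ and $\di(R_1\nabla^\perp\tilde R_2)$ are sums of
  products of first derivatives, and $H^2$ is an algebra. Hence
  \begin{align*}
    \|\PP((\nabla R)^\top\tilde R)\|_{H^3}
    +\|\PP^\perp(R_1\nabla^\perp\tilde R_2)\|_{H^3}
    \lesssim\|R\|_{H^3}\|\tilde R\|_{H^3}.
  \end{align*}
  We insert $W\in\mathcal W$ in the right-hand side of \eqref{eq:fix} and solve by
  Lemma \ref{lem:high}. Since $1+T\le\epsilon^{-2}$, the solution has norm at most
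  \begin{align*}
    C_m\epsilon^{-2n_2}\big(\epsilon^{m/2}+\epsilon^{m/2}\|W\|_{\mathcal W}
    +\epsilon^{-4}\|W\|_{\mathcal W}^2\big),
  \end{align*}
  and the corresponding estimate holds for differences.

  We now fix $m=8n_2+60$. Thus $m$ and $N$ are absolute constants. For small
  $\epsilon$ the above map is a contraction on the ball of radius
  $\epsilon^{m/4}$. Its fixed point satisfies
  $\|R\|_{\cX^3}\lesssim(1+T)^{11/2}\epsilon^{m/4}\le\epsilon$. So we have solved
  \eqref{eq:lag} with
  \begin{align}
    \label{eq:Vbound}
    \|V\|_{\cX^3}\lesssim\epsilon .
  \end{align}

  The map $X(t,\cdot)$ is proper, homotopic to the identity and has Jacobian
  $J>0$, so it is a $C^1$ diffeomorphism of $\Omega$. The functions
  $v=\dot X\circ X^{-1}$ and $\theta=\alpha(X^{-1})_2$ solve \eqref{eq:B} and
  differ from the wave by an element of $C_tH^3$. The standard energy estimates
  show that the solution is unique in this class and retains its $H^N$
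  regularity.

  \emph{Step 2: Damping.} In this step all norms are taken in $L^\infty$, or in
  $L^2$ if $z=0$. We have
  \begin{align*}
    (v_1-y,\ v_2,\ \theta-\alpha y)\circ X=(\dot\chi-\zeta,\ \dot\zeta,\ -\alpha\zeta).
  \end{align*}
  Let $q$ be one of the three functions on the left, and let
  $\tilde q=q\circ X$. The first bound in \eqref{eq:rates} is immediate from
  \eqref{eq:Vbound}. So is the third, because
  $|(\nabla q)\circ X|=|B^{-\top}\nabla\tilde q|
  \lesssim\lambda|\p_1\tilde q|+|\p_2\tilde q|$.

  For the second bound, define a function $\bar q$ of $y$ alone by
  $\bar q(a_2+\zeta_=(a_2))=\tilde q_=(a_2)$. Then
  \begin{align*}
    \|q_{\ne}\|\le2\|q-\bar q\|\lesssim\|\tilde q_{\ne}\|
    +\|\p_2\tilde q_=\|_{L^\infty}\|\zeta_{\ne}\| .
  \end{align*}
  By \eqref{eq:Vbound} this is $\lesssim\epsilon\lambda^{-1/2}$ for $v_1$ and
  $\theta$, and $\lesssim\epsilon\lambda^{-3/2}$ for $v_2$. Finally, $(v_2)_==0$
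  by incompressibility.

  \emph{Step 3: The Lipschitz bound.} By \eqref{eq:Vbound}, the exact solution
  also satisfies \eqref{eq:admU}. After decreasing $\delta$, Lemma \ref{lem:lag}
  and Proposition \ref{prop:key} show that the solution operator of
  \eqref{eq:lin} around it has norm $\lesssim\lambda^{1/2}$ on $L^2$.

  Join the two initial data by a segment, and let $(v_s,\theta_s)$, $0\le s\le1$,
  be the corresponding solutions. For fixed $\epsilon$, their differences from
  the wave are bounded in $C_tH^3$. By the $L^2$ energy estimate and
  interpolation, the difference of the solutions with parameters $s$ and $s'$ is
  $O(|s-s'|)$ in $L^2$ and $o(1)$ in $W^{1,\infty}$ as $s'\to s$. It therefore
  solves \eqref{eq:lin} around $(v_s,\theta_s)$ up to an error $o(|s-s'|)$ in
  $L^2$. So $s\mapsto(v_s,\theta_s)(t)$ is differentiable in $L^2$, and its
  derivative solves \eqref{eq:lin}. Integrating in $s$ gives \eqref{eq:lip}.
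\end{proof}

\section{On the Time Scale}
\label{sec:time}

After a sufficiently large multiple of $\epsilon^{-2}$, the wave has points at
which the shear vanishes and $\p_y\theta_*=-\alpha$. We construct convectively
unstable wave packets near such a point. Their frequency is a fixed power of
$\epsilon^{-1}$, while their growth exceeds every power.

\begin{proof}[Proof of Theorem \ref{thm:time}]
  \emph{Step 1: An overturning point.} Let $A_0=A_0(\alpha)$ be large. By Lemma
  \ref{lem:ode} there is $A=A(\alpha)$ such that $z$ has two zeros in
  $[A_0\epsilon^{-2},\frac12A\epsilon^{-2}]$. Between them lies a time $t_0$ with
  $(t^{1/2}z)'(t_0)=0$. At this time Lemma \ref{lem:ode} gives
  $t_0^{1/2}|z(t_0)|\approx\mathcal M(t_0)\gtrsim\epsilon$. So $t_0|z(t_0)|\ge2$
  if $A_0$ is large. We choose $a^0$ with $t_0z(t_0)\cos a^0=-2$, and set
  \begin{align*}
    T=A\epsilon^{-2}\approx t_0,\qquad k=\lceil t_0^6\rceil,\qquad \xi=-kt_0,\qquad
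    d=(t_0,1).
  \end{align*}
  By \eqref{eq:waveX},
  \begin{align*}
    (Bd)_2=1+t_0z(t)\cos a_1,\qquad (Bd)_1=t_0+t\,(Bd)_2 .
  \end{align*}
  At $(t,a_1)=(t_0,a^0)$ this gives $Bd=(0,-1)$ and $\dt(Bd)=(0,t_0^{-1})$. For
  $t\approx t_0$ we have $|z^{(j)}|\lesssim_jt_0^{-1-j}$, and hence
  $|\dt^j\p_1^n(Bd)|\lesssim_{j}t_0^{1-j}$ for all $j,n\ge0$.

  \emph{Step 2: A growing wave packet.} Fix $m\in\N$ and define $L$ by
  $e^{\sqrt\alpha L}=t_0^{m/4}$. Put $\tilde a=t_0^2(a_1-a^0)$, and consider the
  region $t_0\le t\le t_0+L$, $|\tilde a|\le1$. There $Bd-(0,-1)$ and $\dt(Bd)$
  are $O(L^2/t_0)$, and so are all their $\tilde a$-derivatives. The coefficients
  of $\cL$ and their derivatives in $a_1$ are $O(t_0^2)$. So the coefficients of
  $\cL_{d,k}-\cL_d$, written in the variable $\tilde a$, are
  $O(t_0^5/k+t_0^6/k^2)=O(t_0^{-1})$. Therefore
  \begin{align*}
    \cL_{d,k}=\dt^2-\alpha+t_0^{-1/2}\mathcal E .
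  \end{align*}
  Here $\mathcal E$ is a differential operator of order at most two in each of $t$
  and $\tilde a$. Its coefficients and all their $\tilde a$-derivatives are
  bounded uniformly for small $\epsilon$.

  Take $0\ne\beta\in C_c^\infty(-1,1)$ and let
  $b_0=e^{\sqrt\alpha(t-t_0)}\beta(\tilde a)$. Define $b_{j+1}$ by
  \begin{align*}
    (\dt^2-\alpha)b_{j+1}=-t_0^{-1/2}\mathcal Eb_j,\qquad
    b_{j+1}(t_0)=\dot b_{j+1}(t_0)=0 .
  \end{align*}
  By induction, $b_j$ is supported in $|\tilde a|<1$, and for $i\le2$ and all $n$,
  \begin{align*}
    |\dt^i\p_{\tilde a}^nb_j|\lesssim_{j,n}(t_0^{-1/2}L)^je^{\sqrt\alpha(t-t_0)} .
  \end{align*}
  Let $w$ be given by \eqref{eq:ansatz} with $b=b_0+\dots+b_m$. Then
  $\cL_{d,k}b=t_0^{-1/2}\mathcal Eb_m$. By \eqref{eq:wkb}, for small $\epsilon$,
  \begin{align*}
    \|(w,\dot w)(t_0)\|\lesssim1,\qquad
    \sup_{[t_0,t_0+L]}\|\PP\cL w\|\lesssim_m1,\qquad
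    \|w(t_0+L)\|\gtrsim t_0^{m/4}.
  \end{align*}

  Let $P_\xi=\sup_{t\le T}\|S_\xi(t)\|$. By Lemma \ref{lem:lag} with $\sigma=0$,
  the operator $\Sigma(t)$ at frequency $\xi$ satisfies
  $\|\Sigma(t)\|\lesssim t_0^2P_\xi$ for $t\le T$. Lemma \ref{lem:duhamel} does not
  require smallness of $\epsilon^2T$, and it yields
  \begin{align}
    \label{eq:Pxi}
    t_0^{m/4}\lesssim_mt_0^9P_\xi^2 .
  \end{align}

  \emph{Step 3: Localization in the horizontal frequency.} We now write $l$ for
  the horizontal frequency. By Lemma \ref{lem:euler},
  $\|\mathcal A_\xi\|\le\Lambda:=C|\xi|$ on $[0,T]$. Let
  $l_1=2|\xi|+4\Lambda T\lesssim t_0^8$, and suppose that $Y(0)$ is supported in
  $|l|>l_1$. Since $\mathcal A_\xi$ couples only neighbors, the Dyson series gives
  \begin{align*}
    \|1_{|l|\le2|\xi|}Y(t)\|\le\sum_{n\ge4\Lambda T}\frac{(\Lambda T)^n}{n!}\|Y(0)\|
    \le e^{-\Lambda T}\|Y(0)\| .
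  \end{align*}
  For $t\ge1$ this bounds the last term of \eqref{eq:late}. For $t\le1$ we bound
  that term by $\|Y\|$. Hence $\|Y(t)\|\lesssim\|Y(0)\|$ on $[0,T]$ for such data.

  It follows that $\sup_{t\le T}\|S_\xi(t)1_{|l|\le l_1}\|\ge P_\xi-C$. By
  continuity, the same holds at all nearby frequencies $\xi$, with a larger $C$
  and at a common time $t$. Data at these frequencies with $|l|\le l_1$ satisfy
  $\|\cdot\|_{H^M}\lesssim_Mt_0^{8M}\|\cdot\|_{L^2}$. With \eqref{eq:Pxi} we
  conclude, for $m>36$ and small $\epsilon$, that
  \begin{align*}
    \sup_{t\le T}\|S(t)\|_{H^M\to L^2}\gtrsim_{m,M}t_0^{m/8-9/2-8M}.
  \end{align*}
  Since $t_0\approx\epsilon^{-2}$, the theorem follows by taking $m$ large.
\end{proof}

\end{document}
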